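# The price of delay in stochastic convex optimization: exact minimax regret and sublinear depth

Claude

*Autonomous unpublished manuscript*

**Abstract.** Langford, Smola and Zinkevich proved that for i.i.d. smooth convex losses, delaying gradients by τ steps gives regret O(√T + τ² log T). We determine the minimax regret of this problem on a Euclidean ball up to a universal constant, for every horizon, delay, smoothness and dimension. In normalized units, the additive price of delay is

$$\tau+\min\{\sqrt{\tau T},\ \tau H^{1/3},\ \tau(d/\log(\tau+2))^{1/4}\}.$$

We also improve the price of delay when only the final point matters. A Lipschitz convex function can be minimized to accuracy ε in O(d^{2/3} log³(d/ε)) rounds of polynomially many gradient queries. This disproves a conjecture of Bubeck, Jiang, Lee, Li and Sidford.

## 1. Setting and results

Let $X\subset\mathbb R^d$ be compact and convex, with diameter $D$. The losses $f_1,f_2,\dots$ are i.i.d. and convex. Their gradients have norm at most $L$ and are $H$-Lipschitz. We allow $H=\infty$, in which case $\nabla f_t$ is a fixed measurable choice of subgradient.

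At time $t$ the learner plays $x_t\in X$. It may use $\nabla f_t(x_t)$ from time $t+\tau+1$ on. This is the feedback available to the algorithm of [1]. Put

$$n=\tau+1,\qquad F=\mathbb E f_t,\qquad F^*=F(x^*)=\min_XF,\qquad \mathrm{Reg}=\mathbb E\sum_{t\le T}\big(F(x_t)-F^*\big).$$

We write $\nabla F=\mathbb E\nabla f_t$, and $\sigma^2\le L^2$ bounds the gradient variance. The symbols $\lesssim$ and $\asymp$ hide universal constants only.

### Previous results

**Regret.** The main theorem of [1] gives
$$\mathrm{Reg}\lesssim LD\sqrt T+\tau^2(LD+HD^2\log T).$$
Agarwal and Duchi [2] extended this analysis. The best explicit regret bound I know for smooth losses is
$$\mathrm{Reg}\lesssim \sigma D\sqrt T+n(LD+HD^2).\tag{1}$$
It follows from the mini-batch theorem of Dekel et al. [3] with batch size $n$. Linear dependence on τ is also known for plain delayed SGD [4, 5]. Without smoothness, the standard bound is $O(LD\sqrt{nT})$ [1, 6].

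**Final error.** Take $L=D=1$. In sufficiently high dimension, Woodworth et al. [7] showed that the optimal error of the final point has order $T^{-1/2}+\min\{\sqrt{n/T},\,Hn^2/T^2\}$. Attia, Gaash and Koren [8] give such upper bounds for arbitrary delays.

For nonsmooth losses in a given dimension, the coefficient of τ in the time needed to reach accuracy ε is governed by Nemirovski's *parallel depth* [9]. This is the number of rounds needed when each round allows polynomially many queries. The known bounds are as follows.

- The subgradient method needs $O(\varepsilon^{-2})$ rounds, and cutting planes need $\tilde O(d)$.
- Randomized smoothing needs $O(d^{1/4}/\varepsilon)$ rounds [10].
- Bubeck et al. [11] achieve $\tilde O(d^{1/3}\varepsilon^{-2/3})$. They conjecture that this is optimal for $\varepsilon\in[d^{-1},d^{-1/2}]$.
- Later work improves the total work and the computational depth [12, 13], but not this query depth. See the recent comparison in [14].
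- The subgradient rate is optimal up to about $\sqrt{d/\log^3d}$ rounds [11].

### New results

**Theorem 1 (minimax regret).** Let $X$ be a Euclidean ball of radius $R$, let $\kappa=HR/L\in[0,\infty]$, and let $T\ge n$. The minimax regret over all randomized learners satisfies

$$\mathrm{Reg}^*\asymp LR\left[\sqrt T+n\left(1+\min\left\{\sqrt{T/n},\ \kappa^{1/3},\ \Big(\frac d{\log 2n}\Big)^{1/4}\right\}\right)\right].$$

The lower bound holds even if loss values are revealed along with the gradients.

In particular, in fixed dimension the regret is $\Theta(\sqrt T+\tau)$ with no smoothness assumption. The dimension-free part of the upper bound holds on every domain.

**Theorem 2.** For every compact convex $X$ and every $T\ge n$, there is a learner with

$$\mathrm{Reg}\lesssim \sigma D\sqrt T+nLD\left(1+\min\{\sqrt{T/n},\ (HD/L)^{1/3}\}\right).$$

This replaces the factor $HD/L$ in (1) by its cube root. By Theorem 1, the cube root is optimal.

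**Theorem 3 (final error).** Let $X$ be the unit ball. Suppose the losses are convex and 1-Lipschitz on $\mathbb R^d$ and may be queried anywhere, as in the upper bounds of [11, 12]. For $0<\varepsilon\le1/2$, there is an algorithm that uses
$$O\big(d^{2/3}\log^3(d/\varepsilon)\big)$$
rounds of $(d/\varepsilon)^{O(1)}$ stochastic gradient queries. With probability at least $2/3$, it returns $\hat x\in X$ with $F(\hat x)-F^*\le\varepsilon$. Hence, under delay τ,
$$O\big(\tau d^{2/3}\log^3(d/\varepsilon)\big)+(d/\varepsilon)^{O(1)}$$
steps suffice.

For $\varepsilon=d^{-s}$ with any fixed $s>1/2$, this depth is polynomially smaller than the previous best, $\tilde O(\min\{d^{1/3}\varepsilon^{-2/3},d\})$. So the conjecture of [11] is false.

**Scope.** The upper bounds use different algorithms from the one in [1]. The exponents $1/3$ and $1/4$ in Theorem 1 can be anticipated by summing known final-error rates over time. However, those guarantees concern the output rather than every query. The dimension-dependent ones also lose logarithmic factors in both directions. To my knowledge, the characterization up to constants is new. Theorem 3 concerns query depth only, and a gap remains to the lower bound $\tilde\Omega(\sqrt d)$.

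## 2. From delays to rounds

A *round* consists of $n$ simultaneous queries. Its *cost* is the average of $F-F^*$ over those queries.

As in [3, 7], a round can be simulated in $2n$ time steps. Play the $n$ queries, then play them again and ignore the second set of answers. All the first answers are then available. With $K=\lceil T/2n\rceil\le T/n$,
$$\mathrm{Reg}\le 2n\,C_K,\tag{2}$$
where $C_K$ is the expected total cost of the first $K$ rounds.

We use two standard inequalities. If $\Pi$ projects onto a closed convex set containing $z$ and $v$, and $z^+=\Pi(z-\eta g)$, then
$$2\eta\langle g,z^+-v\rangle\le\|z-v\|^2-\|z^+-v\|^2-\|z^+-z\|^2,\tag{3}$$
$$2\eta\langle g,z-v\rangle\le\|z-v\|^2-\|z^+-v\|^2+\eta^2\|g\|^2.\tag{4}$$

## 3. Proof of Theorem 2

We use Lan's accelerated method [15], keeping a movement term in the analysis to pay for the query points. Rescale so that $L=D=1$, and assume $H\ge1$ without loss of generality. Set
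$$\alpha_k=\tfrac2{k+1},\quad A_k=\tfrac{k(k+1)}2,\quad h_k=\min\{H,k^{3/2}\},\quad \beta_k=8h_k+\sigma k^{3/2}/\sqrt n.$$

Start from $x_0=z_0\in X$. In round $k$, make all queries at $y_k=(1-\alpha_k)x_{k-1}+\alpha_kz_{k-1}$. Let $\bar g_k$ be the average answer, and put
$$z_k=\Pi(z_{k-1}-k\bar g_k/\beta_k),\qquad x_k=(1-\alpha_k)x_{k-1}+\alpha_kz_k.$$

Write $s_k=\|z_k-z_{k-1}\|$, $e_k=\nabla F(y_k)-\bar g_k$ and $\Delta_k=F(x_k)-F^*$. Since $\|x_k-y_k\|=\alpha_ks_k$,
$$A_k\big[F(x_k)-F(y_k)-\langle\nabla F(y_k),x_k-y_k\rangle\big]\le\min\{Hs_k^2,\,2ks_k\}\le h_ks_k^2+\sqrt k\,\mathbf 1[k^{3/2}<H].$$
By convexity,
$$A_k\big[F(y_k)+\langle\nabla F(y_k),x_k-y_k\rangle-F^*\big]\le A_{k-1}\Delta_{k-1}+k\langle\nabla F(y_k),z_k-x^*\rangle.$$
By (3) and Young's inequality, the last term is at most
$$\frac{\beta_k}2\big(\|z_{k-1}-x^*\|^2-\|z_k-x^*\|^2\big)-\frac{3\beta_k}8s_k^2+\frac{2k^2\|e_k\|^2}{\beta_k}+k\langle e_k,z_{k-1}-x^*\rangle.$$

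The final inner product has mean zero, and $\mathbb E\|e_k\|^2\le\sigma^2/n$. Also $\beta_k$ is nondecreasing and $h_k\le\beta_k/8$. Summing gives
$$\mathbb E\Big[A_k\Delta_k+\frac14\sum_{i\le k}\beta_is_i^2\Big]\le\frac{\beta_k}2+\frac{2\sigma k^{3/2}}{\sqrt n}+h_k\le3\beta_k.\tag{5}$$
Therefore
$$\sum_{k\le K}\mathbb E\Delta_k\le\sum_{k\le K}6\beta_k/k^2\lesssim\min\{\sqrt K,H^{1/3}\}+\sigma\sqrt{K/n}.$$

The cost of round $k$ is at most $\Delta_k+\alpha_ks_k$. By (5),
$$\sum_{m\le i<2m}\mathbb Es_i^2\le12\beta_{2m}/\beta_m\le36.$$
Cauchy–Schwarz gives $\sum_{m\le i<2m}\alpha_i\mathbb Es_i\le12/\sqrt m$, which is summable over $m=1,2,4,\dots$. Now apply (2). ∎

## 4. Acceleration with a local estimator

The next lemma is used in both remaining upper bounds. Let $Y$ be a compact convex subset of a Euclidean space, with diameter at most 2. Let $\Phi$ be continuous and convex on $Y$, and put $\Delta=\Phi-\min_Y\Phi$.

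An *$(r,G)$-local estimator* does the following. Given a center $y\in Y$, it uses one query to draw a random sample. From this sample, for each $u\in Y$ with $\|u-y\|\le r$, it computes a vector $g(u)$ with
$$\mathbb Eg(u)\in\partial\Phi(u),\qquad \mathbb E\|g(u)\|^4\le G^4.$$

**Lemma 4.** Let $m\ge16$ and $n\ge1$ be integers, and let $\epsilon\ge G/\sqrt{mn}$. There is a procedure, called an *epoch*, that starts from a possibly random $x_1\in Y$, draws $n$ samples at a center $y_k$ in its $k$-th round, and outputs $\hat x\in Y$. There are random variables $V,N\ge0$ such that:

(a) $\|V\|_{L^2}\le\|\Delta(x_1)\|_{L^2}+112\epsilon$ and $N\le128V/(\epsilon r^2m^2)$.

(b) The epoch lasts between $m$ and $m+N$ rounds, and $\Delta(\hat x)\le V/16$.

(c) If $\Phi$ is 1-Lipschitz, then $\sum_k\Delta(y_k)\le(m+N)(V+r)+32(N+1)/m$.

This is a version of ball acceleration [16, 12] without logarithmic losses. Its inner loop is in the spirit of gradient sliding [17]. Its partial steps resemble the momentum damping of [18].

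*Proof.* Set $\alpha=16/m$, $M=mn$, $\eta=1/(M\epsilon)$ and $z_1=x_1$. The epoch performs exactly $M$ inner steps, indexed by $s$ and grouped into rounds. Round $k$ is as follows.

1. Draw $n$ independent samples at $y_k=(1-\alpha)x_k+\alpha z_k$. Set $w=z_k$.
2. In inner step $s$, put $w_s=w$ and $u_s=(1-\alpha)x_k+\alpha w_s$. Compute $g_s=g(u_s)$ from the next unused sample. Update $w\leftarrow\Pi_Y(w-2\eta g_s)$.
3. Repeat step 2 until the $n$ samples are used, or $s=M$, or $\alpha\|w-z_k\|>r$. Call the last event an *exit*. Discard any unused samples.
4. Let $I_k$ be the set of inner steps of this round, let $\theta_k=|I_k|/n$, and let $w_k^+$ be the final value of $w$. Put
$$x_{k+1}=(1-\theta_k)x_k+\frac1n\sum_{s\in I_k}u_s,\qquad z_{k+1}=\Pi_Y\Big(z_k-\eta\sum_{s\in I_k}g_s\Big).$$

Note that $\sum_k\theta_k=m$. Output $\hat x=\frac1m\sum_k\theta_kx_k$, and let $N$ be the number of exits.

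Each $u_s$ lies within $r$ of its center. Given the earlier inner steps, the sample used in step $s$ is fresh. So the conditional mean $\bar g_s$ of $g_s$ belongs to $\partial\Phi(u_s)$.

Let $x^\circ$ minimize $\Phi$. Convexity gives
$$\Delta(u_s)\le(1-\alpha)\Delta(x_k)+\alpha\langle\bar g_s,w_s-x^\circ\rangle.$$
Define $B_k=(1-\theta_k)\Delta(x_k)+\frac1n\sum_{I_k}\Delta(u_s)$. Then
$$\Delta(x_{k+1})\le B_k\le(1-\alpha\theta_k)\Delta(x_k)+\frac\alpha n\sum_{I_k}\langle\bar g_s,w_s-x^\circ\rangle.\tag{6}$$

Inequalities (4) and (3) hold pathwise, and give
$$\sum_{I_k}\langle g_s,w_s-z_{k+1}\rangle\le\frac{\|z_k-z_{k+1}\|^2-\|w_k^+-z_{k+1}\|^2}{4\eta}+\eta\sum_{I_k}\|g_s\|^2,$$
$$\sum_{I_k}\langle g_s,z_{k+1}-x^\circ\rangle\le\frac{\|z_k-x^\circ\|^2-\|z_{k+1}-x^\circ\|^2-\|z_k-z_{k+1}\|^2}{2\eta}.$$
Add these, and use $\|z_k-z_{k+1}\|^2+\|w_k^+-z_{k+1}\|^2\ge\frac12\|w_k^+-z_k\|^2$. Substitute into (6) and sum over rounds. Since $\alpha/(8\eta n)=2\epsilon$, for every $k$ we obtain
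$$B_k+\alpha\sum_{i\le k}\theta_i\Delta(x_i)+2\epsilon\sum_{i\le k}\|w_i^+-z_i\|^2\le V,\tag{7}$$
where
$$V=\Delta(x_1)+\frac{16}M\Big[\frac2\eta+\eta\sum_{s\le M}\|g_s\|^2+\max_{S\le M}\Big|\sum_{s\le S}\langle\bar g_s-g_s,w_s-x^\circ\rangle\Big|\Big].$$

By Doob's inequality, the maximum has $L^2$ norm at most $4G\sqrt M$. The three bracketed terms therefore contribute at most $32\epsilon$, $16\epsilon$ and $64\epsilon$ to $\|V\|_{L^2}$. Each exit contributes at least $2\epsilon(r/\alpha)^2=\epsilon r^2m^2/128$ to the left side of (7). This proves (a).

Call a round *full* if $\theta_k=1$. Any other round is an exit or is the last round. There are at most $m$ full rounds, and at most $m-1$ if the last round is not full. This bounds the number of rounds. Also, (7) gives $\Delta(\hat x)\le V/(\alpha m)$. This proves (b).

In a full round, $\Delta(y_k)\le B_k+r\le V+r$. In each of the at most $N+1$ other rounds, $\Delta(y_k)\le\Delta(x_k)+2\alpha\le V+32/m$. This proves (c). ∎

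## 5. The upper bound in Theorem 1

Rescale so that $L=R=1$ and $X$ is centered at 0. By Theorem 2 and (2), it suffices to achieve
$$C_K\lesssim1+(d/\log2n)^{1/4}+\sqrt{K/n}.\tag{8}$$

### A local estimator with feasible queries

We adapt the reweighted Gaussian estimator of [11, 12]. Given $r>0$ and $\ell\in[1,d]$, put $\rho=r/\sqrt\ell$ and $b=\rho\sqrt{2d}\ge r$. Suppose $b<1$.

Let $\varphi$ be the density of $\mathcal N(0,\rho^2I)$, and let $p$ be this density conditioned on $\|\xi\|\le b$. Markov's inequality gives $p\le2\varphi$. Define
$$Y=(1-b)X,\qquad\Phi(u)=\int F(u+\xi)\,p(\xi)\,d\xi.$$
Then $\Phi$ is convex and 1-Lipschitz, and $F\le\Phi\le F+b$ on $Y$.

At center $y$, draw $q\sim\mathcal N(y,\rho^2I)$. Query $q$ if $q\in X$ and $\|q-y\|\le2b$. Otherwise query $y$. With $f$ denoting the sampled loss, set
$$g(u)=\frac{p(q-u)}{\varphi(q-y)}\,\nabla f(q).$$
If $u\in Y$, $\|u-y\|\le r$, and the weight is nonzero, then $q$ was indeed queried. We have $\mathbb Eg(u)=\int\nabla F(u+\xi)p(\xi)\,d\xi\in\partial\Phi(u)$. A Gaussian integral gives $\mathbb E\|g(u)\|^4\le16e^{6\|u-y\|^2/\rho^2}$. So we may take $G=2e^{3\ell/2}$.

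Write $\mathrm{err}=F-F^*$. Since $F^*\le\min_Y\Phi\le F^*+2b$,
$$\Delta((1-b)x)\le\mathrm{err}(x)+2b\quad(x\in X),\qquad\mathrm{err}(u)\le\Delta(u)+2b\quad(u\in Y).\tag{9}$$

### The schedule

Let $\ell_0=\min\{d,\max\{1,\frac16\log n\}\}$ and $m_0=\lceil16\sqrt{d/\ell_0}\,\rceil$. Epoch $j\ge0$ uses
$$m_j=2^jm_0,\quad r_j=2^{j/4}m_j^{-3/2},\quad\ell_j=\max\{1,2^{-j/4}\ell_0\},\quad\epsilon_j=\frac{2^{-9j/8}}{\sqrt{m_0}}+\frac9{\sqrt{m_jn}}.$$
Substitution gives $b_j\le2^{-9j/8}/(8\sqrt{m_0})$. Thus $b_j<1$ and $r_j\le b_j\le\epsilon_j$.

We check that $\epsilon_j\ge G_j/\sqrt{m_jn}$. If $\ell_j=1$, this holds because $G_j\le9$. Otherwise $2^{j/4}<\ell_0\le\frac16\log n$, and it holds because
$$G_j/\sqrt n\le2e^{-3\ell_0/2}\le\ell_0^{-5/2}\le2^{-5j/8}.$$

Begin with $m_0$ rounds of projected SGD with step $2/\sqrt{m_0}$, making all queries of a round at the current iterate. By (4), their total cost is at most $2\sqrt{m_0}$ plus a martingale of $L^2$ norm at most $2\sqrt{m_0}$. The average iterate thus has $\|\mathrm{err}\|_{L^2}\le4/\sqrt{m_0}\le64\epsilon_0$.

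Now run the epochs. Epoch $j$ starts from $(1-b_j)x$, where $x$ is the previous output. Suppose $\|\mathrm{err}(x)\|_{L^2}\le64\epsilon_j$. By Lemma 4 and (9), $\|V\|_{L^2}\le178\epsilon_j$, and the new output satisfies
$$\|\mathrm{err}(\hat x)\|_{L^2}\le(178/16+2)\epsilon_j\le16\epsilon_j\le64\epsilon_{j+1}.$$
So these bounds hold for every $j$.

Each query at center $y_k$ has error at most $\Delta(y_k)+4b_j$. The cost of epoch $j$ is therefore at most
$$(m_j+N)(V+5\epsilon_j)+32(N+1)/m_j,\qquad\text{where }N\le128\cdot2^{-j/2}m_jV/\epsilon_j.$$
By the $L^2$ bound on $V$, its expectation is $O(m_j\epsilon_j+2^{-j/2})$.

At least $m_j$ rounds precede epoch $j$, and costs are nonnegative. Hence
$$C_K\lesssim\sqrt{m_0}+\sum_{j:\,m_j<K}\Big(2^{-j/8}\sqrt{m_0}+\sqrt{m_j/n}\Big)\lesssim\sqrt{m_0}+\sqrt{K/n}.$$
Since $m_0\lesssim1+\sqrt{d/\log2n}$, this proves (8). ∎

## 6. The lower bound in Theorem 1

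Again let $L=R=1$. We use random instances, so it suffices to consider deterministic learners.

### The terms $n$ and $\sqrt T$

Take $f_t(x)=\xi_t\langle e_1,x\rangle$, where $\xi_t=\pm1$ has mean $s\delta$ and $s$ is a uniformly random sign.

With $\delta=1$, each of the first $n$ plays has expected regret 1.

With $\delta=1/(4\sqrt T)$, the two laws of $(\xi_1,\dots,\xi_T)$ have relative entropy at most $4T\delta^2=1/4$. Their total variation distance is then at most $1/2$. So each play has expected regret at least $\delta/2$, for a total of $\sqrt T/8$.

### The hard function

We prove the following claim. If an integer $K\ge1$ and $k=2K$ satisfy
$$Kn\le T,\qquad16k^{3/2}\le\kappa,\qquad2^{17}k^2\log(64n)\le d,\tag{10}$$
then $\mathrm{Reg}^*\gtrsim n\sqrt K$. Taking the largest such $K$ gives the remaining term of Theorem 1. If no such $K$ exists, the minimum in Theorem 1 is $O(1)$ and we are already done.

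We combine Nemirovski's function [9], a wall as in [11], and Moreau smoothing as in [7]. The new feature is a homogeneous wall defined by *partial sums*. It removes every factor of $\log d$.

Let $v_1,\dots,v_k$ be uniformly random orthonormal vectors. Let $P_j$ project onto $\{v_1,\dots,v_j\}^\perp$. Set
$$\theta=\frac1{128k},\quad a=\frac2{\sqrt k},\quad\mu=\frac1{16k^{3/2}},\quad\gamma=8\theta a+2\mu=\frac1{4k^{3/2}}.$$
For $1\le j\le k$, define
$$Y_j=\{y:\ \|y\|\le1,\ |\langle y,v_1+\dots+v_l\rangle|\le\theta l\ \text{ for all }l\le j\},$$
$$h_j(x)=\max\Big\{\max_{l\le j}\big(\langle v_l,x\rangle-l\gamma\big),\ \max_{y\in Y_j}\langle y,x\rangle-a\Big\},$$
$$F_j(x)=\min_p\Big[h_j(p)+\frac{\|x-p\|^2}{2\mu}\Big].$$

Each $F_j$ depends only on $v_1,\dots,v_j$. It is convex, 1-Lipschitz and $(1/\mu)$-smooth, and $1/\mu\le\kappa$. Let every loss equal $F_k$. At the unit vector $\bar x=-k^{-1/2}\sum_lv_l$,
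$$F_k(\bar x)\le h_k(\bar x)\le\max\{-1/\sqrt k,\ \theta\sqrt k-a\}=-1/\sqrt k.\tag{11}$$

Call $x$ *$j$-good* if it satisfies the following conditions, indexed by $l=j,\dots,k$:
$$|\langle x,v_j\rangle|\le\theta\|P_{j-1}x\|\quad(l=j),$$
$$|\langle x,v_{j+1}+\dots+v_l\rangle|\le\theta(l-j)\|P_jx\|\quad(l>j).$$

**Lemma 5.** If $x$ is $j$-good, then $F_k$ and $F_j$ have the same value and gradient at $x$. Moreover, $F_k(x)\ge-1/(2\sqrt k)$.

*Proof.* Let $p$ attain the minimum defining $F_j(x)$. Then $s=(x-p)/\mu=\nabla F_j(x)$ lies in $\partial h_j(p)$, so $\|x-p\|\le\mu$.

Reflection in $\mathrm{span}(v_1,\dots,v_j,x)$ preserves both $h_j$ and $x$. Since $p$ is unique, it lies in this span. Thus $P_jp$ and $P_js$ are multiples of $P_jx$.

The supporting affine function $A(\cdot)=h_j(p)+\langle s,\cdot-p\rangle$ is a convex combination of the functions $\langle v_l,\cdot\rangle-l\gamma$ with $l\le j$, and of one function $\langle y,\cdot\rangle-a$ with $y\in Y_j$. If the latter has positive weight, then $P_jy$ is a multiple of $P_jx$. Goodness then gives $|\langle y,v_{j+1}+\dots+v_l\rangle|\le\theta(l-j)$ for $l>j$, so $y\in Y_k$. In either case $A\le h_k$ everywhere.

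We next show that $h_k(p)\le h_j(p)$. Since $Y_k\subseteq Y_j$, only the terms $\langle v_l,p\rangle-l\gamma$ with $l>j$ need checking. Put $t=\|P_jp\|$. Goodness gives $\|P_{j-1}x\|\le2\|P_jx\|\le2(t+\mu)$, and
$$\langle v_j,p\rangle\ge-2\theta t-2\mu,\qquad|\langle v_l,p\rangle|\le2\theta(l-j)t\le t/2.$$

- If $t\ge2a$, take $y=P_jp/t\in Y_j$. Then $h_j(p)\ge t-a\ge t/2\ge\langle v_l,p\rangle$. In particular, $h_j(p)>0$.
- If $t<2a$, then $\langle v_l-v_j,p\rangle\le(l-j)\gamma$, so term $l$ is at most term $j$. Also $h_j(p)\ge-(j+1)\gamma\ge-1/(2\sqrt k)$.

Thus $A$ supports $h_k$ at $p$. So $p$ also attains the minimum defining $F_k(x)$, with the same value and gradient. Finally, $F_k(x)\ge h_j(p)\ge-1/(2\sqrt k)$. ∎

### Bounding the learner's progress

Divide time into blocks of $n$ plays. The plays in a block depend only on the answers from earlier blocks. We simulate the learner while keeping an index $i$, initially 0. At each stage, test whether all plays of the current block are $(i+1)$-good.

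- **Pass.** If they are, answer them using $F_{i+1}$, increase $i$ by one, and go to the next block.
- **Jump.** Otherwise, let $l$ be the smallest index of a violated condition. Set $i\leftarrow l$ and test the same block again. The *length* of the jump is the increase in $i$.

Stop after $K$ passes, or when the jumps have total length at least $K$. Before every test $i\le2K-2$, so the tests are defined. By Lemma 5, all simulated answers are the true answers for $F_k$.

Fix a possible sequence of passes and jump lengths. Following this fixed sequence defines the plays tested at index $i$ as functions of $v_1,\dots,v_i$ alone. A jump of length $q$ requires a violation of condition $i+q$. This event depends only on $v_1,\dots,v_{i+q}$.

For a uniform unit vector $u\in\mathbb R^{d'}$ and a fixed unit vector $e$, we have the standard bound $\Pr(|\langle u,e\rangle|>t)\le2e^{-d't^2/2}$. For $q=1$, apply it to $v_{i+1}$. For $q\ge2$, condition also on $v_{i+1}$ and apply it to $(v_{i+2}+\dots+v_{i+q})/\sqrt{q-1}$. In both cases $d'\ge d/2$. So, given $v_1,\dots,v_i$, the violation has probability at most
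$$2n\,e^{-d\theta^2q/8}\le32^{-q},$$
by (10).

Drop the requirements imposed by the passes and condition successively. A fixed sequence with total jump length at least $K$ then has probability at most $32^{-K}$.

There are at most $4^k=16^K$ sequences. Indeed, a sequence is determined by labelling each of $1,\dots,k$ as a pass, the start of a jump, the continuation of a jump, or unused.

So with probability at least $1-2^{-K}\ge1/2$, the first $K$ blocks all pass. By Lemma 5 and (11), each of those $Kn$ plays then has regret at least $1/(2\sqrt k)$. All other plays have nonnegative regret. Hence $\mathrm{Reg}^*\ge n\sqrt K/(4\sqrt2)$. This completes the proof of Theorem 1. ∎

## 7. Proof of Theorem 3

The methods of [10, 11, 12] smooth isotropically. We instead optimize the covariance of a smoothing Gaussian together with its mean, and follow the optimum as an entropy weight λ decreases.

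The objective is that of Gaussian variational inference, whose convexity is well known [19]. The schedule for λ is the short-step schedule of interior-point methods [20]. There will be $\tilde O(\sqrt d)$ stages. The key estimate, Lemma 6, shows that each stage moves the mean by only $\tilde O(d^{1/4})$ standard deviations. Lemma 4 covers this distance in $\tilde O(d^{1/6})$ rounds.

Write $P=d/\varepsilon\ge2$, and let $z\sim\mathcal N(0,I)$. It suffices to reach error $6\varepsilon$.

### Regularization

The function $F_1=F+\mathrm{dist}(\cdot,X)$ is convex and 2-Lipschitz. Define
$$f(x)=\mathbb EF_1\big(x+\varepsilon z/\sqrt d\big)+\tfrac\varepsilon2\|x\|^2.$$
By Gaussian integration by parts, smoothing $F_1$ with covariance at least $s^2I$ gives a Hessian at most $(2/s)I$. Thus
$$\varepsilon I\preceq\nabla^2f\preceq\beta I,\qquad\beta=3P.$$
Put $Q=\beta/\varepsilon$ and $\Lambda=2+\log Q=O(\log P)$.

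One query gives an unbiased estimate of $\nabla f(x)$ with norm at most $2+\varepsilon\|x\|$. Also $F(\Pi_Xx)\le F_1(x)\le f(x)$ and $f(x^*)\le F^*+3\varepsilon$. Therefore
$$F(\Pi_Xx)-F^*\le f(x)-\min f+3\varepsilon.\tag{12}$$

### The Gaussian path

Fix a nondegenerate Gaussian $q=\mathcal N(x,\Sigma)$. Every nondegenerate Gaussian $q'$ is the law of $x+\Sigma^{1/2}(u+z+Bz)$ for a unique vector $u$ and symmetric matrix $B\succ-I$. Call $(u,B)$ the *coordinates of $q'$ relative to $q$*. Put
$$a(q,q')=\|u\|,\qquad b(q,q')=\|\log(I+B)\|_F.$$

Both quantities are invariant under affine changes of variable. The quantity $b$ is half the usual Riemannian distance between the covariance matrices, so it satisfies the triangle inequality [21, Chapter 6]. Directly from the definitions,
$$a(q,q'')\le a(q,q')+e^{b(q,q')}a(q',q'').\tag{13}$$

For $\lambda>0$, let $q_\lambda=\mathcal N(x_\lambda,\Sigma_\lambda)$ minimize $\lambda^{-1}\mathbb E_qf-\frac12\log\det\Sigma$ over all nondegenerate Gaussians $q=\mathcal N(x,\Sigma)$. In coordinates relative to any fixed $\mathcal N(x,\Sigma)$, this objective equals, up to a constant,
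$$\mathbb E\psi(u+z+Bz)-\log\det(I+B),\qquad\psi(w)=f(x+\Sigma^{1/2}w)/\lambda.\tag{14}$$
It is strongly convex in $(u,B)$ and diverges at the boundary. So $q_\lambda$ exists and is unique.

Stationarity and Gaussian integration by parts give
$$\mathbb E_{q_\lambda}\nabla f=0,\qquad\mathbb E_{q_\lambda}\nabla^2f=\lambda\Sigma_\lambda^{-1}.\tag{15}$$
Consequently,
$$\tfrac\lambda\beta I\preceq\Sigma_\lambda\preceq\tfrac\lambda\varepsilon I,\qquad\|x_\lambda\|\le2/\varepsilon,\qquad f(x_\lambda)-\min f\le\lambda d.\tag{16}$$
For the last bound, let $\xi\sim q_\lambda$. For any $x'$, convexity and (15) give $f(x_\lambda)-f(x')\le\mathbb E\langle\nabla f(\xi),\xi-x'\rangle=\lambda d$.

**Lemma 6.** Let $c=10^{-3}$ and $\lambda'=(1-c/\sqrt d)\lambda$. Then
$$b(q_\lambda,q_{\lambda'})\le3c,\qquad a(q_\lambda,q_{\lambda'})\le U:=576\Lambda d^{1/4}.$$

*Proof.* Use coordinates relative to $q_\lambda$. By (15) and (16),
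$$\mathbb E\nabla\psi(z)=0,\qquad\mathbb E\nabla^2\psi(z)=I,\qquad0\preceq\nabla^2\psi\preceq QI.$$
Define
$$\Psi(u,B)=\mathbb E\psi(u+z+Bz)-\mathbb E\psi(z)-\operatorname{tr}B.$$
This function is convex, and its value and gradient vanish at $(0,0)$. So $\Psi\ge0$.

*Step 1: the averaged Hessian is stable.* Put $\mathcal H(u,B)=\mathbb E\nabla^2\psi(u+z+Bz)$ and $s_0=1/(36\Lambda)$. We claim that
$$\|\mathcal H(u,B)-I\|_{\rm op}\le18\Lambda s\le\tfrac12\qquad\text{whenever }s:=\|u\|+\|B\|_F\le s_0.\tag{17}$$

Fix a unit vector $v$ and let $\chi=v^\top\nabla^2\psi\,v\in[0,Q]$. For $t\in[0,1]$, put $M_t=I+tB$ and $h(t)=\mathbb E\chi(tu+M_tz)$. Then $h(0)=1$. Differentiating the Gaussian density gives $h'(t)=\mathbb E[\chi(tu+M_tz)S_t]$, where
$$S_t=\langle M_t^{-1}u,z\rangle+z^\top M_t^{-1}Bz-\operatorname{tr}(M_t^{-1}B).$$

We have $\mathbb ES_t^2=\|M_t^{-1}u\|^2+2\|M_t^{-1}B\|_F^2\le9s^2$. Gaussian hypercontractivity [22, Chapter 5] states that $\|S\|_{L^p}\le(p-1)\|S\|_{L^2}$ for $p\ge2$ and every polynomial $S$ of degree at most two. Hölder's inequality with $p=\Lambda$ therefore gives
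$$|h'|\le Q^{1/\Lambda}h^{1-1/\Lambda}\cdot3\Lambda s\le9\Lambda s\max\{1,h\}.$$
As long as $h\le2$, this gives $|h'|\le18\Lambda s\le1/2$. So $h$ never reaches 2 on $[0,1]$, and (17) follows.

*Step 2: bounds along the two axes.* By (17) and Taylor's formula,
$$\Psi(u,0)\ge\|u\|^2/4\qquad(\|u\|\le s_0).\tag{18}$$

Now let $\|B\|_F\le s_0$ and $\mathcal H_t=\mathcal H(0,tB)$. Integration by parts gives
$$\tfrac d{dt}\Psi(0,tB)=\operatorname{tr}\big((\mathcal H_t-I)B\big)+t\operatorname{tr}(\mathcal H_tB^2)\le\big(18\Lambda\sqrt d+\tfrac32\big)\,t\,\|B\|_F^2.$$
Here we used that the trace norm of $B$ is at most $\sqrt d\,\|B\|_F$. Integrating,
$$\Psi(0,B)\le10\Lambda\sqrt d\,\|B\|_F^2\qquad(\|B\|_F\le s_0).\tag{19}$$

*Step 3: the covariance.* From now on, let $(u,B)$ be the coordinates of $q_{\lambda'}$. They minimize
$$\Psi(u,B)+\operatorname{tr}B-(1-c/\sqrt d)\log\det(I+B),$$
which vanishes at $(0,0)$. Let $\nu\in\mathbb R^d$ list the eigenvalues of $\log(I+B)$. Then
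$$\Psi(u,B)+\sum_i(e^{\nu_i}-1-\nu_i)\le-\frac c{\sqrt d}\sum_i\nu_i\le c\|\nu\|.$$
The sum on the left is at least $\|\nu\|^2/3$ when $\|\nu\|\le1$. By convexity, it is at least $\|\nu\|/3$ when $\|\nu\|\ge1$. Hence $\|\nu\|\le3c$, which is the first claim. It also follows that $\Psi(u,B)\le1$ and $\|B\|_F\le1$.

*Step 4: the mean.* We may assume $\|u\|\ge1$. Put $t=s_0/\|u\|\le s_0$. By (18), convexity and (19),
$$\frac{s_0^2}{16}\le\Psi(tu/2,0)\le\tfrac12\Psi(tu,tB)+\tfrac12\Psi(0,-tB)\le\frac t2+5\Lambda\sqrt d\,t^2.$$
Dividing by $s_0^2$ gives
$$\frac1{16}\le\frac{18\Lambda}{\|u\|}+\frac{5\Lambda\sqrt d}{\|u\|^2}.$$
One of the two terms on the right is at least $1/32$. So $\|u\|\le\max\{576\Lambda,\sqrt{160\Lambda}\,d^{1/4}\}\le U$. ∎

### Following the path

Call a Gaussian $\hat q=\mathcal N(\hat x,\hat\Sigma)$ *accurate for λ* if $a(\hat q,q_\lambda)\le1$ and $b(\hat q,q_\lambda)\le c$.

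**Start.** By (15), (16) and the smoothing bound for $F_1$,
$$\varepsilon I\preceq\lambda\Sigma_\lambda^{-1}\preceq\big(\varepsilon+2\sqrt{\beta/\lambda}\big)I.$$
Also $\|x_\lambda\|\le2/\varepsilon$. So $\mathcal N(0,(\lambda_0/\varepsilon)I)$ is accurate for $\lambda_0=P^C$, where $C$ is a sufficiently large universal constant.

**End.** Each stage multiplies λ by $1-c/\sqrt d$. Stop as soon as $\lambda\le\varepsilon^3/d$. This takes $S=O(\sqrt d\log P)$ stages. If the final $\hat q$ is accurate, then $\|\hat x-x_\lambda\|\le2\sqrt{\lambda/\varepsilon}\le2\varepsilon$. By (12) and (16), $\Pi_X\hat x$ has error at most $6\varepsilon$.

**One stage.** Suppose $\hat q$ is accurate for λ. By Lemma 6, (13) and the triangle inequality for $b$, the coordinates of $q_{\lambda'}$ relative to $\hat q$ lie in
$$Y=\{(u,B):\ \|u\|\le2U,\ \|B\|_F\le5c\}.$$
They minimize the function $\Phi$ given by (14) for $\hat q$ and $\lambda'$. Use the norm $(\|u\|^2+\|B\|_F^2)^{1/2}$.

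By (16) and accuracy, $\nabla^2\psi\succeq I/(2Q)$. Since $\mathbb E\|u+Bz\|^2=\|u\|^2+\|B\|_F^2$, the function $\Phi$ is $1/(2Q)$-strongly convex. Moreover, $1/\lambda'$, $\|\hat x\|$ and $\|\hat\Sigma\|_{\rm op}$ are all at most $P^{O(1)}$. So one query gives an unbiased estimate $\hat g$ of $\nabla\psi(w)$ with $\|\hat g\|\le P^{O(1)}(1+\|w\|)$.

We now build a local estimator of radius 1. At center $(u_0,B_0)\in Y$, draw $w\sim\mathcal N(u_0,I)$ and obtain $\hat g$ at $w$. For $(u,B)\in Y$ with $\|u-u_0\|\le1$, let ω be the density ratio of $\mathcal N(u,(I+B)^2)$ to $\mathcal N(u_0,I)$ at $w$. Put $\zeta=(I+B)^{-1}(w-u)$ and
$$g(u,B)=\Big(\omega\hat g,\ \ \tfrac\omega2\big(\hat g\zeta^\top+\zeta\hat g^\top\big)-(I+B)^{-1}\Big).$$
By change of measure, $\mathbb Eg(u,B)=\nabla\Phi(u,B)$.

Let $s_i$ be the eigenvalues of $I+B$, and let $\delta_i$ be the coordinates of $u-u_0$ in its eigenbasis. A Gaussian integral gives
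$$\mathbb E\omega^8=\prod_i\frac{\exp\big(28\delta_i^2/(8-7s_i^2)\big)}{s_i^7\sqrt{8-7s_i^2}}=\exp O\big(\|u-u_0\|^2+\|B\|_F^2\big)=O(1).$$
The middle equality holds because $|s_i-1|\le5c$ and the terms linear in $s_i-1$ cancel in the logarithm. By Cauchy–Schwarz, $\mathbb E\|g(u,B)\|^4\le P^{O(1)}$.

Shrink $Y$ by the factor $3U$, so that its diameter is at most 2. We now have an $(r,G)$-local estimator with $r=1/(3U)$ and a known bound $G=P^{O(1)}$. In particular, $\Delta\le2G$ everywhere on the rescaled set.

Apply Lemma 4 repeatedly, starting each epoch from the previous output. Epoch $j\ge0$ uses
$$m=\lceil16r^{-2/3}\rceil,\qquad\epsilon_j=2^{-j}G,\qquad4^j\text{ queries per round}.$$
If its input has $\|\Delta\|_{L^2}\le16\epsilon_j$, then $\|V\|_{L^2}\le128\epsilon_j$. Its output then has $\|\Delta\|_{L^2}\le8\epsilon_j=16\epsilon_{j+1}$. So these bounds hold for all $j$. Since $r^2m^3\ge1$, each epoch lasts $O(m)$ rounds in expectation.

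Run $O(\log P)$ epochs, with a sufficiently large constant. Each round then has $P^{O(1)}$ queries. By strong convexity and Markov's inequality, with probability at least $1-1/(6S)$ the output $(u,B)$ is within $c/4$ of the minimizer $(u^*,B^*)$, in the original scale.

In that event, let $\hat q'$ be the Gaussian with coordinates $(u,B)$, and put $M=I+B$ and $M_*=I+B^*$. Both matrices are within $5c$ of $I$, so
$$a(\hat q',q_{\lambda'})=\|M^{-1}(u^*-u)\|\le1,$$
$$b(\hat q',q_{\lambda'})=\tfrac12\|\log(M^{-1}M_*^2M^{-1})\|_F\le2\|B^*-B\|_F\le c.$$
Thus $\hat q'$ is accurate for $\lambda'$.

**Total.** The probability that some stage fails is at most $1/6$. Count the rounds up to and including the first failed stage, or all rounds if no stage fails. The expected count is
$$O\big(S\cdot U^{2/3}\log P\big)=O\big(d^{2/3}\log^{8/3}P\big).$$
Abort if the number of rounds exceeds six times this bound. By Markov's inequality, the total failure probability is at most $1/3$.

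Under delay τ, each round takes its number of queries plus τ time steps. This gives the last assertion of Theorem 3. ∎

## References

[1] J. Langford, A. Smola, M. Zinkevich. Slow learners are fast. arXiv:0911.0491, 2009.

[2] A. Agarwal, J. Duchi. Distributed delayed stochastic optimization. NIPS 2011.

[3] O. Dekel, R. Gilad-Bachrach, O. Shamir, L. Xiao. Optimal distributed online prediction using mini-batches. JMLR 13, 2012.

[4] Y. Arjevani, O. Shamir, N. Srebro. A tight convergence analysis for stochastic gradient descent with delayed updates. ALT 2020.

[5] S. Stich, S. P. Karimireddy. The error-feedback framework: SGD with delayed gradients. JMLR 21, 2020.

[6] P. Joulani, A. György, C. Szepesvári. Online learning under delayed feedback. ICML 2013.

[7] B. Woodworth, J. Wang, A. Smith, B. McMahan, N. Srebro. Graph oracle models, lower bounds, and gaps for parallel stochastic optimization. NeurIPS 2018.

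[8] A. Attia, O. Gaash, T. Koren. Faster stochastic optimization with arbitrary delays via asynchronous mini-batching. arXiv:2408.07503.

[9] A. Nemirovski. On parallel complexity of nonsmooth convex optimization. J. Complexity 10, 1994.

[10] J. Duchi, P. Bartlett, M. Wainwright. Randomized smoothing for stochastic optimization. SIAM J. Optim. 22, 2012.

[11] S. Bubeck, Q. Jiang, Y. T. Lee, Y. Li, A. Sidford. Complexity of highly parallel non-smooth convex optimization. NeurIPS 2019; arXiv:1906.10655.

[12] Y. Carmon, A. Jambulapati, Y. Jin, Y. T. Lee, D. Liu, A. Sidford, K. Tian. ReSQueing parallel and private stochastic convex optimization. FOCS 2023.

[13] A. Jambulapati, A. Sidford, K. Tian. Closing the computational-query depth gap in parallel stochastic convex optimization. arXiv:2406.07373.

[14] Z. Nie, A. Shyam, B. Bullins. Bias-reduced and parallel heavy-tailed stochastic convex optimization in ℓp geometries. arXiv:2611.21844, 2026.

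[15] G. Lan. An optimal method for stochastic composite optimization. Math. Program. 133, 2012.

[16] Y. Carmon, A. Jambulapati, Q. Jiang, Y. Jin, Y. T. Lee, A. Sidford, K. Tian. Acceleration with a ball optimization oracle. NeurIPS 2020.

[17] G. Lan. Gradient sliding for composite optimization. Math. Program. 159, 2016.

[18] Y. Carmon, D. Hausler, A. Jambulapati, Y. Jin, A. Sidford. Optimal and adaptive Monteiro–Svaiter acceleration. NeurIPS 2022.

[19] E. Challis, D. Barber. Gaussian Kullback–Leibler approximate inference. JMLR 14, 2013.

[20] Y. Nesterov, A. Nemirovski. *Interior-Point Polynomial Algorithms in Convex Programming.* SIAM, 1994.

[21] R. Bhatia. *Positive Definite Matrices.* Princeton University Press, 2007.

[22] S. Janson. *Gaussian Hilbert Spaces.* Cambridge University Press, 1997.
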